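\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\renewcommand{\P}{\mathbf P}
\renewcommand{\O}{\mathcal O}
\newcommand{\A}{\mathbf A}
\newcommand{\CC}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\LL}{\mathbf L}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
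\newcommand{\sC}{\mathscr C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\DM}{DM}

\title{On the Chow ring of the Hurwitz space of degree six covers of $\P^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the stack of curvilinear algebras of rank six with an open substack of the stack of icosahedrally equivariant $E_8$-bundles on $\P^1$. We deduce that, in every genus, the rational Chow ring of the Hurwitz space of degree six covers is finite dimensional and isomorphic to its pure cohomology. It follows that the Chow groups of the space of simply branched sextic covers vanish in a range of positive codimensions growing linearly with the genus. This answers the stable form of a question of Patel and Vakil in the first degree beyond the classical parametrizations.
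\end{abstract}

\maketitle

\section{Introduction}

This paper concerns algebraic cycles on the Hurwitz space $\cH_{d,g}$ of degree $d$, genus $g$ covers of $\P^1$, taken modulo automorphisms of the target, and on its open subset $\cH^s_{d,g}$ of simply branched covers. Chow groups and cohomology have rational coefficients. The {\sl pure cohomology} of a smooth variety or Deligne--Mumford stack $Y$ is the lowest weight part $\bigoplus_k W_kH^k(Y)$.

We prove:

\begin{maintheorem}\label{thm:main}
Let $2\le d\le 6$ and $g\ge 2$, and let $Y$ be $\cH_{d,g}$ or $\cH^s_{d,g}$. The cycle class map
$$A^*(Y)\longrightarrow \bigoplus_k W_kH^k(Y)$$
is an isomorphism. In particular, $A^*(Y)$ is finite dimensional, and a homologically trivial cycle on $Y$ is zero in $A^*(Y)$.
\end{maintheorem}

The case of interest is $d=6$. To explain why, we review the earlier work. Patel and Vakil \cite{PV} proved that $A^*(\cH_{3,g})$ is generated by $\kappa_1$ and that $A^*(\cH^s_{3,g})=\Q$. They then raised the following problem.

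\begin{question}[Patel--Vakil]\label{question}
Does $A^i(\cH^s_{d,g})$ vanish for all $i>0$, whatever the degree and genus?
\end{question}

For $i=1$ this is the Picard rank conjecture. After work of Deopurkar--Patel \cite{DP}, Mullane \cite{Mu} and Landesman--Levy \cite{LL}, it was recently proved by Wen \cite{Wen}. In higher codimension, Canning and Larson \cite{CL} proved the vanishing for $d=4,5$ in a range of $i$ growing linearly with $g$. Landesman and Levy proved the corresponding statement in cohomology for every $d$. But their methods do not see homologically trivial cycles. As far as we know, for $d\geq 6$ and large $g$ it was not even known whether $A^2(\cH^s_{d,g})$ is finite dimensional.

The results on Chow rings rest on structure theorems for covers of degree $3$, $4$ and $5$ \cite{Mi,CE,Ca}, whose arithmetic counterparts culminate in \cite{Bh}. These express a cover as a section of a vector bundle, and no such description is available in degree six. (For what is known about constructing sextic covers, see \cite{Ge,FV}.) We prove a structure theorem of a different kind.

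Let $G$ be the complex simple group of type $E_8$. Borovik discovered an icosahedral subgroup $\Gamma\subset G$ whose centralizer is the symmetric group $\fS_6$. Let $\sC=[\P^1/\Gamma]$, an orbifold line with stacky points of orders $2$, $3$ and $5$. The inclusion $\Gamma\subset G$ defines a rigid $G$-bundle on $\sC$ with automorphism group $\fS_6$. So the stack $B\fS_6$ of \'etale sextic algebras is open in $\Bun_G(\sC)$. We show that this extends across the discriminant. Let $\cB$ be the stack of locally free algebras of rank six whose geometric fibers are {\sl curvilinear}, that is, generated by one element.

\begin{maintheorem}\label{thm:structure}
The inclusion $B\fS_6\subset\Bun_G(\sC)$ extends to an open immersion $\cB\to\Bun_G(\sC)$. Consequently, the stack of degree six covers of a fixed $\P^1$ by smooth curves is an open substack of the stack of $E_8$-bundles on the orbifold surface $\P^1\times\sC$.
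\end{maintheorem}

Theorem \ref{thm:main} turns Question \ref{question} in degree six into a question about cohomology. Combining it with \cite{LL}, we obtain:

\begin{maintheorem}\label{thm:vanishing}
There is a constant $\epsilon>0$ such that, for all $g\geq2$,
$$A^i(\cH^s_{6,g})=0\qquad\text{if}\quad 1\le i\le\epsilon g\quad\text{or}\quad i\ge g+4.$$
\end{maintheorem}

Note that $\dim\cH^s_{6,g}=2g+7$. There is also a consequence for the moduli space of curves.

\begin{corollary}\label{cor:gonality}
For every $g\geq 2$, the locus of curves of gonality at most six in $\cM_g$ has finite dimensional Chow groups.
\end{corollary}

Theorem \ref{thm:main} has three ingredients:
\begin{enumerate}
\item Theorem \ref{thm:structure}, which replaces covers by bundles on $\P^1\times\sC$.
\item A proof that the motive of the stack of all such bundles is built from Tate motives. Here we use the {\sl other} ruling, and view a bundle as a family of bundles on $\P^1$ parametrized by $\sC$.
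\item A weight argument, which passes from this large stack to the Hurwitz space inside it.
\end{enumerate}

Borovik's subgroup has been studied in \cite{CG2,LS,Lu}. Its relevance here was suggested to us by the work of Weyman and his collaborators (see \cite{CLW}) relating codimension four Gorenstein ideals with $n$ generators to the root system $E_n$: six general points of $\P^4$ lie on nine quadrics. Ingredient (2) combines the stratification of instanton spaces by jumping lines, as in \cite{BHMM}, with Langton's elementary modifications \cite{La,He}. Ingredient (3) extends Totaro's theorem on linear varieties \cite{To1}.

\subsection{Remark on the remaining codimensions}
We do not settle Question \ref{question} for $d=6$ and $\epsilon g<i\le g+3$. In that range we prove that $A^i(\cH^s_{6,g})$ equals $W_{2i}H^{2i}(\cH^s_{6,g})$, but we do not compute this group. Any improvement of the stable range in cohomology, for instance by the methods of \cite{Ma}, improves Theorem \ref{thm:vanishing} accordingly.

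\subsection{Outline of the paper}
Section \ref{sec:prelim} collects facts about Borovik's subgroup and about bundles on orbifold lines. Section \ref{sec:tate} introduces Tate stacks and contains the weight argument. Theorem \ref{thm:structure} is proved in section \ref{sec:structure}. In section \ref{sec:surface} we show that the stack of bundles on the surface is Tate. The remaining results are deduced in section \ref{sec:chow}.

\subsection{Notation and conventions}
The ground field is $\CC$. Stacks are algebraic and locally of finite type, with affine stabilizers; for mapping stacks see \cite{HR}. Strata carry their reduced structure. We fix a maximal torus $T\subset G$ with cocharacter lattice $\Lambda$, and write $\fg$ for the Lie algebra of $G$. For $\beta\in\Lambda$ we put $|\beta|^2=\sum_\alpha\langle\alpha,\beta\rangle^2$, the sum running over the roots of $G$. We use the following stacks throughout.
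\begin{enumerate}
\item[$\cB^s$:] the open substack of $\cB$ with the two points $\CC^6$ and $\CC[y]/(y^2)\times\CC^4$.
\item[$\cY$:] the smooth stack $\Bun_G(\sC)$.
\item[$\cM$:] the stack $\Map(\P^1,\cY)=\Bun_G(\P^1\times\sC)$.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Borovik's subgroup}

\begin{theorem}[Borovik \cite{Bor}; see also \cite{CG2,LS}]
The group $G$ has a subgroup $\Gamma$, isomorphic to the alternating group on five letters, whose centralizer is isomorphic to $\fS_6$.
\end{theorem}

The normalizer of $\Gamma$ is the maximal closed subgroup $(\Gamma\times\fS_6).2$. We fix an identification of the centralizer with $\fS_6$, a transposition $\tau\in\fS_6$, and an element $\gamma\in\Gamma$ of order three. Note that $\fg^\Gamma=0$. Let $\widetilde\Gamma$ be the binary icosahedral group, which is the universal central extension of $\Gamma$.

We use the classification of elements of small order in $G$ \cite{CG1}. The centralizer of an involution is either $(SL_2\times E_7)/\mu_2$ or a connected group of type $D_8$. Centralizers of elements of orders $2,3,5$ have dimensions at least $120,80,48$. An element of order three attaining the bound has centralizer $SL_9/\mu_3$, under which $\fg=\mathfrak{sl}_9\oplus\bigwedge^3\CC^9\oplus\bigwedge^6\CC^9$.

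\begin{lemma}\label{lem:centralizers}
The centralizer of $\tau$ in $G$ is $(SL_2\times E_7)/\mu_2$, and that of $\gamma$ is $SL_9/\mu_3$.
\end{lemma}

\begin{proof}
The centralizer of $\tau$ contains $\Gamma$ and a $3$-cycle commuting with $\Gamma$. If it had type $D_8$, lifting to the spin group would give a homomorphism $\widetilde\Gamma\to O_{16}$ whose centralizer is finite of order divisible by three. But the centralizer of a finite subgroup of $O_{16}$ is a product of general linear, orthogonal and symplectic groups. If it is finite, it is a $2$-group.

For the second assertion, let $\gamma_p\in\Gamma$ have order $p$. The Euler characteristic of the local system $\fg$ on $\sC$ is
$$0=2\dim\fg^\Gamma=\dim\fg^{\gamma_2}+\dim\fg^{\gamma_3}+\dim\fg^{\gamma_5}-248.$$
Since $120+80+48=248$, all three bounds are attained.
\end{proof}

The inclusion of $\Gamma$ in the centralizer of $\tau$ lifts to $(\varphi,\psi)\colon\widetilde\Gamma\to SL_2\times E_7$, and
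\begin{equation}\label{eq:branching}
\fg=\mathfrak{sl}_2\oplus\mathfrak e_7\oplus(\CC^2\otimes\CC^{56}).
\end{equation}
Since $\fg^\Gamma=0$, the homomorphism $\varphi$ is nontrivial. It therefore defines a faithful action of $\Gamma$ on the line $\LL=\P(\CC^2)$. From now on $\sC=[\LL/\Gamma]$ for this action.

\subsection{Bundles on a weighted projective line}\label{sec:X}
Let $X=\P(1,N)$, the $N$th root stack of $\P^1$ at $0$. We have $H^1(X,\O(m))=0$ for $m\ge0$ and $H^0(X,\O(m))=0$ for $m<0$.

Let $L\subset G$ be a connected reductive subgroup containing $T$. For $\beta\in\Lambda$, let $E_\beta$ be the $L$-bundle induced from $\O(1)$ by $\beta$. Let $P_\beta\subset L$ be the parabolic subgroup whose roots satisfy $\langle\alpha,\beta\rangle\ge0$. The following facts are classical for $N=1$. For general $N$ the classification is in \cite{MT}, and the semicontinuity can be checked after pullback along $\P^1\to X$, $[a:b]\mapsto[a:b^N]$.

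\begin{enumerate}
\item[(X1)] Every $L$-bundle on $X$ is isomorphic to some $E_\beta$. We call $\beta$ its {\sl type}; it is unique up to the Weyl group of $L$. The group $\Aut(E_\beta)$ is connected and preserves the evident $P_\beta$-reduction, which we call the {\sl canonical reduction}. A $P_\beta$-bundle with Levi part $E_\beta$ is split, that is, induced from $\O(1)$ by $\beta$.
\item[(X2)] In a family, $|\beta|$ is upper semicontinuous, and the type is locally constant on its level sets. A family of constant type $\beta$ over a reduced base is the same as an $\Aut(E_\beta)$-torsor.
\end{enumerate}

\begin{lemma}\label{lem:opposite}
Let $E$ be an $L$-bundle of type $\beta'$ with a parabolic reduction whose Levi part is $E_\beta$. Then $|\beta'|\le|\beta|$, with equality only if $E\cong E_\beta$. If equality holds and the parabolic is $P_{-\beta}$, then the given reduction is everywhere opposite to the canonical one.
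\end{lemma}

\begin{proof}
The bundle $E$ specializes to $E_\beta$, so the first claim follows from (X2). In the situation of the second, $\ad E$ has an increasing filtration $F_{\le j}$ and a decreasing filtration $F^{\ge j}$, both with graded pieces $\O(j)^{n_j}$. For the largest $j$, the map $F^{\ge j}\to\ad E/F_{<j}$ is a constant square matrix. It is injective because $\Hom(\O(j),F_{<j})=0$. Thus $\ad E=F^{\geq j}\oplus F_{<j}$, and descending induction shows that the filtrations are opposite.
\end{proof}

\subsection{Parahoric bundles}\label{sec:parahoric}
For $x\in\Lambda_\Q$, let $K_x\subset G(\CC((z)))$ be the parahoric subgroup generated by $T(\CC[[z]])$ and the groups of the affine roots $a$ with $a(x)\ge0$. Its reductive quotient $L_x$ is the connected subgroup of $G$ containing $T$ whose roots are the linear parts of the affine roots vanishing at $x$. For small $\varepsilon>0$, the group $K_{x+\varepsilon\beta}$ is the preimage in $K_x$ of $P_\beta\subset L_x$.

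A {\sl bundle of level $x$} at a point of a curve is a $G$-bundle on the complement of the point, together with a reduction to $K_x$ of the torsor of its trivializations on the punctured formal disc. Level $0$ gives ordinary bundles. A bundle of level $x$ has a {\sl residual} $L_x$-torsor. A bundle of level $x+\varepsilon\beta$ is the same as a bundle of level $x$ with a $P_\beta$-reduction of the residual torsor.

Bundles on a root stack of order $N$ are the same as bundles of level $x$, where $x$ runs through the points of $\frac1N\Lambda$ in the closed fundamental alcove. This equivalence holds in families, where $x$ is locally constant, and the residual torsor corresponds to the restriction to the stacky point. See \cite{BS}; the argument is local on the curve.

\section{Tate stacks: Chow rings of open substacks}\label{sec:tate}

\subsection{Tate stacks}
Let $\DM$ be Voevodsky's category of motives over $\CC$ with rational coefficients, with arbitrary direct sums. The six operations on rational motives extend to Artin stacks \cite[Appendix A]{Kh}; see also \cite[Appendix A]{HPL}. For a stack $\cX$ with structure map $p$, put $M_c(\cX)=p_!\Q$. This is the motivic form of cohomology with compact supports.

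Call a motive {\sl Tate} if it lies in the smallest triangulated subcategory of $\DM$ which contains all $\Q(j)$ and is closed under direct sums. This subcategory is closed under colimits, summands and tensor products. Call $\cX$ {\sl Tate} if $M_c(\cX)$ is. This depends only on the reduced stack.

\begin{lemma}[Compare \cite{To2}]\label{lem:tate}
\leavevmode
\begin{enumerate}
\item Products, disjoint unions, and open and closed substacks of Tate stacks are Tate; here ``open and closed'' means both at once. If two of a stack, a closed substack and its complement are Tate, so is the third.
\item If $\cX$ has an upper semicontinuous function to a well-ordered set with Tate level sets, then $\cX$ is Tate.
\item A torsor under a vector bundle stack over a Tate stack is Tate.
\item Let $\cX'\to\cX$ be a flag bundle, or a finite surjection on whose geometric fibers a finite group of $\cX$-automorphisms acts transitively. If $\cX'$ is Tate, so is $\cX$.
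\item Let $\cE\to\cX$ be a torsor under a connected linear group $H$. Then $\cE$ is Tate if and only if $\cX$ is. In that case $\cE\times^HR$ is Tate for every Tate scheme $R$ with an $H$-action.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the K\"unneth formula and the localization triangle. Part (2) follows by transfinite induction, since $M_c$ takes increasing unions of open substacks to colimits. Part (3) is homotopy invariance. In (4), $M_c(\cX)$ is a summand of $M_c(\cX')$.

For (5), factor $\cE\to\cX$ as a tower of affine bundles and $\Gm$-torsors over a full flag bundle. By localization and the Leray--Hirsch theorem, $\cE$ is Tate if $\cX$ is. Conversely, smooth descent expresses $M_c(\cX)$ as a colimit of twists and shifts of the $M_c(\cE\times H^n)$. For the last claim, apply this to the torsor $\cE\times R\to\cE\times^HR$.
\end{proof}

\subsection{The cycle class map}
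An open substack of a Tate stack is usually not Tate. The next result shows that weak control of its complement is enough for our purpose.

\begin{proposition}\label{prop:cycle}
Let $\cX$ be a Tate stack and let $\widetilde D$ be a closed Tate substack of a $\P^1$-bundle over $\cX$, with image $D\subset\cX$. Let $Y$ be a connected component of $\cX\setminus D$ which is a smooth separated Deligne--Mumford stack of finite type. Then $A^*(Y)\to\bigoplus_kW_kH^k(Y)$ is an isomorphism.
\end{proposition}

\begin{proof}
We use Bondarko's weight structure on compact motives \cite{Bon}. We normalize it so that Chow motives have weight $0$, the shift $[1]$ raises weights by one, and $M_c$ of a variety has weights $\le0$. There are no nonzero maps from weights $\le-1$ to weights $\ge0$. The weight structure restricts to compact Tate motives, where the objects of weight $0$ are the finite sums of the $\Q(j)[2j]$.

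On compact motives consider the cohomological functors
$$F_1(M)=\bigoplus_i\Hom(M,\Q(-i)[-2i]),\qquad F_2(M)=\bigoplus_k\big(\mathrm{gr}^W_kH^k(M)\big)^\vee.$$
Hodge realization gives a transformation $F_1\to F_2$. The motive $M_c(Y)$ is that of the coarse space, so it is compact. By Poincar\'e duality, the transformation at $M_c(Y)$ is the map in the statement.

Both functors vanish in weights $\le-1$. We claim that $F_1\to F_2$ is an isomorphism on every compact Tate motive $M$ of weights $\le0$. This is clear in weight exactly $0$. In general, take a triangle of compact Tate motives $M'\to M\to M_0$, with $M_0$ of weight $0$ and $M'$ of weights $\le-1$. Then
$$F_j(M)=\operatorname{coker}\big(F_j(M'[1])\to F_j(M_0)\big).$$
This gives surjectivity for all such $M$. Surjectivity for $M'[1]$ then gives injectivity for $M$.

Say that an arbitrary motive has weights $\le w$ if every map to it from a compact motive factors through a compact motive of weights $\le w$. This condition is stable under extensions, summands and filtered colimits. For any stack, $M_c$ has weights $\le 0$. Indeed, by stratifying we reduce to a quotient $[Z/GL_r]$. Its $M_c$ is the colimit of the motives $M_c(Z_m)(e_m)[2e_m]$, where the $Z_m$ are the usual approximations by algebraic spaces built from Stiefel varieties, of relative dimension $e_m$.

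Let $K$ and $R$ be the fibers of $M_c(\cX)\to M_c(\widetilde D)$ and $M_c(D)\to M_c(\widetilde D)$. We have a triangle
$$M_c(\cX\setminus D)\longrightarrow K\longrightarrow R.$$
Here $K$ is Tate of weights $\le0$. Moreover $R$ has weights $\le-1$. To see this, stratify each quasi-compact open subset of $D$ so that the reduced preimage $\widetilde D_a$ of each stratum $D_a$ is either finite \'etale over it or the whole $\P^1$-bundle. Then $M_c(D_a)\to M_c(\widetilde D_a)$ is split injective, so its cone has weights $\le0$.

Extend the linear duals of $F_1$ and $F_2$ to homological functors on $\DM$ by the filtered colimits
$$\widehat F_j(M)=\varinjlim_{M'\to M,\ M'\text{ compact}}F_j(M')^\vee.$$
They vanish on $R$ and $R[-1]$, so $\widehat F_j(M_c(\cX\setminus D))=\widehat F_j(K)$. A map from a compact motive to $K$ factors through a compact motive of weights $\le0$, then through a compact Tate motive, and hence through the weight $\le0$ truncation of the latter. By the claim, $\widehat F_2(K)\to\widehat F_1(K)$ is an isomorphism. The same therefore holds for $M_c(\cX\setminus D)$ and for its summand $M_c(Y)$.
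\end{proof}

\section{Sextic algebras as $E_8$-bundles}\label{sec:structure}

In this section we prove Theorem \ref{thm:structure}. We regard points of $\cY$ as $\Gamma$-equivariant $G$-bundles on $\LL$. Let $P_1$ be the trivial bundle, with $\Gamma$ acting through its inclusion in $G$. Then $\Aut P_1=\fS_6$ and
\begin{equation}\label{eq:acyclic}
H^*(\sC,\ad P_1)=\big(\fg\otimes H^*(\LL,\O)\big)^\Gamma=0.
\end{equation}
So $P_1$ defines an open substack $B\fS_6\subset\cY$.

\subsection{Simple branching}\label{sec:simple}

\begin{proposition}\label{prop:simple}
The inclusion $B\fS_6\subset\cY$ extends to an open immersion $\cB^s\to\cY$.
\end{proposition}

\begin{proof}
Let $u$ be a coordinate on $\A^1=H^1(\LL,\O(-2))$, and consider the universal extension
$$0\to\O(-1)\to W_u\to\O(1)\to0,$$
with the Euler sequence at $u=1$. It is equivariant for $SL_2\times\Gm$, where $\Gm$ acts with opposite weights $\pm1$ on the two ends and with weight two on $u$. Take the product of its $SL_2$-frame bundle with the trivial $E_7$-bundle, let $\widetilde\Gamma$ act through $(\varphi,\psi)$, and extend the structure group to $G$. The center of $\widetilde\Gamma$ now acts trivially. We obtain a family $P_u$ in $\cY$ whose member at $u=1$ is the bundle $P_1$ above.

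The family is equivariant for $H=(\Gm\times C_{E_7}(\psi))/\mu_2$. Since $\widetilde\Gamma$ is perfect, the stabilizer of $u=1$ is the whole centralizer $\langle\tau\rangle\times\fS_4$ of $\tau$ in $\fS_6$. Here $\tau=-1\in\Gm$. Thus $H=\Gm\times\fS_4$.

At $u=0$, \eqref{eq:branching} gives
\begin{equation}\label{eq:adzero}
\ad P_0=\O(2)\oplus\O\oplus\O(-2)\ \oplus\ \mathfrak e_7\otimes\O\ \oplus\ \CC^{56}\otimes(\O(1)\oplus\O(-1)).
\end{equation}
The sections of $\O(2)$, $\mathfrak e_7\otimes\O$ and $\CC^{56}\otimes\O(1)$ are the three summands in \eqref{eq:branching}, so they have no invariants. Hence $H^0(\sC,\ad P_0)$ and $H^1(\sC,\ad P_0)$ are one-dimensional. The latter is $H^1(\LL,\O(-2))$, so the family is versal at $0$.

The automorphism group of $P_0$ as a bundle on $\LL$ is a semidirect product of $(\Gm\times E_7)/\mu_2$ and a unipotent group, both normalized by $\Gamma$. The invariants in the unipotent group have zero Lie algebra, so they are trivial. Therefore $\Aut P_0=H$.

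It follows that $[\A^1/H]\to\cY$ is representable and \'etale. Its image $\cY^s$ is open and has two points, and the map is an isomorphism over the reduced closed point. The family $\CC[y]/(y^2-u)\times\CC^4$ gives a map $[\A^1/H]\to\cB^s$ with the same properties. Over the open point both maps are $B(\langle\tau\rangle\times\fS_4)\to B\fS_6$. A square formed by an open substack and an \'etale neighborhood of its complement is a pushout \cite[Theorem B]{Ry}. So $\cB^s$ and $\cY^s$ are pushouts of the same diagram.
\end{proof}

Write $\pi$ for projections with fiber $\LL$, and $(-1)$ for the twist by $\O_\LL(-1)$. The complex $R\pi_*(\ad P_u(-1))$ on $\A^1$ is acyclic for $u\ne0$, so it defines a divisor supported at $0$. (No invariants are taken here.)

\begin{lemma}\label{lem:sixty}
This divisor has multiplicity $60$.
\end{lemma}

\begin{proof}
By \eqref{eq:adzero}, and up to an overall sign, $\Gm$ acts on $H^0(\LL,\ad P_0(-1))$ with $56$ weights equal to $1$ and two weights equal to $2$. It acts on $H^1$ with the opposite weights. So the determinant has weight $120$, while $u$ has weight $2$.
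\end{proof}

\subsection{Arbitrary branching}
Let $V=\A^6$ be the space of monic sextic polynomials, with discriminant divisor $\Delta$. The map $V\to\cB$, $f\mapsto\CC[y]/(f)$, is smooth and surjective. The preimage $V^s$ of $\cB^s$ has complement of codimension two. Proposition \ref{prop:simple} gives a $G$-bundle $P$ on $V^s\times\LL$.

\begin{proposition}\label{prop:extend}
The bundle $P$ extends to $V\times\LL$.
\end{proposition}

We first prove three lemmas. Recall that on a smooth variety, sections of an affine morphism extend across closed subsets of codimension two. Thus isomorphisms of $G$-bundles extend across such subsets. Since $GL(\fg)/G$ is affine, a $G$-bundle extends if and only if the reflexive extension of its adjoint bundle is locally free. In particular it always extends on a surface.

The first lemma is a standard local Lefschetz statement.

\begin{lemma}\label{lem:lefschetz}
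Let $\cF$ be a reflexive sheaf on the spectrum of a regular local ring of dimension at least four. If its restriction to the punctured spectrum $U_0$ of a regular hypersurface $s=0$ is free, then $\cF$ is free.
\end{lemma}

\begin{proof}
Let $U$ be the punctured spectrum. The module $H^1(U,\cF)$ is finitely generated, by Grothendieck's finiteness theorem for local cohomology. Multiplication by $s$ on it is surjective, because $H^1(U_0,\O)=0$. So it vanishes, and a basis on $U_0$ lifts to a map $\O^r\to\cF$. This map is an isomorphism along $U_0$, hence outside a set of dimension at most one, hence everywhere.
\end{proof}

\begin{lemma}\label{lem:slice}
Let $\zeta\in\LL$ be a fixed point of $\gamma$. The restriction of $P$ to $V^s\times\{\zeta\}$ extends to $V$.
\end{lemma}

\begin{proof}
The action of $\gamma$ reduces the structure group of this restriction to $SL_9/\mu_3$, by Lemma \ref{lem:centralizers}. It suffices to extend the associated $PGL_9$-torsor. Indeed, the $SL_9/\mu_3$-torsor is a finite \'etale cover of it, and will extend by purity.

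Over $V\setminus\Delta$ the $PGL_9$-torsor is associated with a homomorphism $\fS_6\to PGL_9$. The Schur multiplier of $\fS_6$ has order two and $9$ is odd, so this lifts to a linear representation $Q$.

Now consider the family $P_u$. The fiber of $W_u$ at $\zeta$ splits into the eigenlines of a lift of $\gamma$. So our torsor on $[\A^1/H]$ is pulled back from $BH$, with $\Gm$ acting through the torus of $SL_2$ that fixes $\zeta$. This is a coroot $\alpha^\vee$ of $G$, for a maximal torus containing $\gamma$, and $\alpha^\vee(-1)=\tau$. As $\gamma$ acts nontrivially on $\LL$, we have $\alpha(\gamma)\ne1$. Thus $\pm\alpha$ is a weight of $\bigwedge^3\CC^9$, and the image of $\alpha^\vee(a)$ in $PGL_9$ is $\mathrm{diag}(a,a,a,1,\dots,1)^{\pm1}$. Its two weight spaces are the eigenspaces $Q_+$ and $Q_-$ of $\tau$.

Consequently, at the generic point of $\Delta$ the projective bundle is given by one of the lattices $Q_+\oplus\sqrt u\,Q_-$ and $\sqrt u\,Q_+\oplus Q_-$. After tensoring $Q$ with the sign character if necessary, it is the first. This is the lattice defined by the module of covariants $(\CC[y_1,\dots,y_6]\otimes Q)^{\fS_6}$, where the $y_i$ are the roots of $f$. That module is locally free on all of $V$, because the polynomial ring is free over the symmetric polynomials. Its projectivization is the desired extension.
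\end{proof}

\begin{lemma}\label{lem:plane}
Let $v\in V$, and let $V_2$ be a general plane through $v$. Near $v$, the restriction of $P$ to $(V_2\setminus v)\times\LL$ extends to $V_2\times\LL$.
\end{lemma}

\begin{proof}
We work near $v$. Let $V_1\subset V_2$ be a general line through $v$. It meets $\Delta$ at $v$ with multiplicity at most five, because the discriminant of $f+c$ is a polynomial of degree exactly five in the constant $c$.

Let $\cF$ be the reflexive extension of $\ad P$ to the threefold $V_2\times\LL$. It is locally free outside a finite $\Gamma$-invariant set $\Sigma\subset\{v\}\times\LL$. Its restriction $\cF_1$ to $V_1\times\LL$ is torsion free, and $\cF_1^{\vee\vee}/\cF_1$ has length $\ell_p>0$ at each $p\in\Sigma$.

By Lemma \ref{lem:sixty}, the divisor of the perfect complex $R\pi_*\cF(-1)$ on $V_2$ is $60\Delta$. Restrict to $V_1$. The sheaves $\pi_*\cF_1(-1)$ and $\pi_*\cF_1^{\vee\vee}(-1)$ vanish, being torsion free and generically zero. Hence $R^1\pi_*\cF_1(-1)$ has length at most $300$ at $v$, and it contains $\pi_*\big((\cF_1^{\vee\vee}/\cF_1)(-1)\big)$. So
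\begin{equation}\label{eq:budget}
\sum_{p\in\Sigma}\ell_p\le300.
\end{equation}

We claim that $60$ divides each $\ell_p$. Let $B^6$ be a small ball about $p$ in the threefold, and $B^4$ its intersection with $V_1\times\LL$. Since $\pi_4(G)=0$, there is a continuous trivialization of $P$ on $B^6\setminus p$. Together with a finite free resolution of $\cF$, it defines a class in the topological $K$-group $K^0(B^6,B^6\setminus p)$. The restriction of this class to $K^0(B^4,B^4\setminus p)=\mathbf Z\cdot[\O_p]$ is zero, because $S^3\to S^5$ is null-homotopic. That restriction is the class of $\cF_1$. So the class of $\cF_1^{\vee\vee}$, with the same trivialization, is $\ell_p[\O_p]$.

On the other hand, $\cF_1^{\vee\vee}$ is the adjoint bundle of a $G$-bundle on $B^4$, and the trivialization comes from one of this $G$-bundle. Its class therefore lies in the image of $\pi_3(G)\to\pi_3(GL(\fg))$. This image has index $60$, the Dynkin index of the adjoint representation of $E_8$. The claim follows.

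Every orbit of $\Gamma$ on $\LL$ has at least $12$ points. As $12\cdot60>300$, the inequality \eqref{eq:budget} forces $\Sigma$ to be empty.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:extend}]
Let $\cF$ be the reflexive extension of $\ad P$ to $V\times\LL$, and let $Z\subset V$ be the image of the locus where it is not locally free. Suppose that $Z$ is nonempty, of codimension $k\ge2$. A general affine subspace $V_k$ of dimension $k$ meets $Z$ in a nonempty finite set, and $\cF|_{V_k\times\LL}$ is reflexive. Choose $v\in V_k\cap Z$ and a general flag $v\in V_2\subset\dots\subset V_k$, and work near $v$. It suffices to show that $\cF|_{V_k\times\LL}$ is locally free, since this contradicts $v\in Z$.

For $k=2$ this is Lemma \ref{lem:plane}. For $k\ge3$, Lemmas \ref{lem:slice} and \ref{lem:lefschetz} show that $\cF|_{V_k\times\LL}$ is free at $(v,\zeta)$. So it is locally free outside a finite set. Its restriction to $V_2\times\LL$ extends across this finite set as a vector bundle, by Lemma \ref{lem:plane}. By Lemma \ref{lem:lefschetz} the same is true on $V_3\times\LL,\dots,V_k\times\LL$ in turn.
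\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
The $\Gamma$-action and the descent datum along $V\to\cB$ extend uniquely to the extension of $P$. We obtain a morphism $\Phi\colon\cB\to\cY$.

We first show that $\Phi$ is smooth. Let $E\in\cM$ correspond to a map $\P^1\to\cY$ sending the generic point to $B\fS_6$. By \eqref{eq:acyclic}, the direct images of $\ad E$ on $\P^1$ are torsion. So $H^2(\P^1\times\sC,\ad E\otimes\O_{\P^1}(m))=0$ for every $m$. Taking $m=0$ and $m=-1$, we see that $\cM$ is smooth at $E$, and that evaluation $\cM\to\cY$ at any point of $\P^1$ is smooth at $E$.

Let $f\in V$, and regard it as a cover $\P^1\to\P^1$. Choose a point $t$ where it is unbranched. Let $Z$ be the manifold of genus zero sextic covers which are unbranched over $t$, with the sheets over $t$ numbered. Let $Z'$ be the space of maps $\P^1\to\cY$ with an identification of the value at $t$ with $P_1$. It is smooth by the above. Its objects have no automorphisms, so it is an algebraic space.

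The map $Z\to Z'$ given by $\Phi$ is injective, since a smooth cover is determined by its \'etale part. By Proposition \ref{prop:simple}, it is an open immersion on the dense set of simply branched covers. An injective holomorphic map between manifolds of the same dimension is a local isomorphism. So evaluation at $0$ is a smooth map $Z\to\cY$. It factors through $\Phi$, and $\cB$ is smooth. Hence $\Phi$ is smooth at the algebra $\CC[y]/(f)$.

Now $V\times_\cB V\to V\times_\cY V$ is a map of affine schemes which are smooth over each factor $V$. By Proposition \ref{prop:simple} it is an isomorphism over $V^s\times V^s$, so outside codimension two in source and target. It is therefore an isomorphism. Thus $\Phi$ is a smooth monomorphism, that is, an open immersion.

Finally, a sextic cover of $\P^1$ by a smooth curve has curvilinear fibers, so it is a map $\P^1\to\cB$. Factoring through $\cB$ and having smooth total space are open conditions on $\cM$.
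\end{proof}

\section{The stack of bundles on the surface}\label{sec:surface}

Let $X=\P(1,N)$ for some $N\geq1$. This section is devoted to the following result.

\begin{theorem}\label{thm:surface}
The stack $\Bun_G(X\times\sC)$ is Tate.
\end{theorem}

A bundle on $X\times\sC$ has the same type on all but finitely many of the fibers $X\times\{z\}$. We remove the exceptional fibers by a sequence of modifications, and stratify the stack according to the course of this process.

\subsection{Spaces of reductions}
We use the notation of section \ref{sec:X}.

\begin{lemma}\label{lem:reductions}
Let $E$ be an $L$-bundle on $X$, let $B\subset L$ be a Borel subgroup containing $T$, and let $\beta\in\Lambda$. The scheme $R(\beta)$ of $B$-reductions of $E$ of degree $\beta$ is Tate. So is the scheme of $P_{-\beta}$-reductions of $E$ with Levi part isomorphic to $E_\beta$.
\end{lemma}

\begin{proof}
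Let $R_{p,q}$ be the variety of coprime pairs in $H^0(\O(p))\oplus H^0(\O(q))$, up to scalars. Stratify the projective space of all nonzero pairs by the degree $e$ of the greatest common divisor. Each stratum receives a finite bijection from $\P H^0(\O(e))\times R_{p-e,q-e}$. By induction, $R_{p,q}$ is Tate.

If $\beta$ is dominant, a $B$-bundle of degree $\beta$ is split. Then $R(\beta)$ is empty or is the flag variety of the centralizer of $\beta$ in $L$.

Otherwise choose a simple root $\alpha$ with $\langle\alpha,\beta\rangle<0$. Map $R(\beta)$ to the scheme of reductions to the corresponding minimal parabolic, and stratify the target by the type of the Levi part. The types which occur are $\beta'=\beta+j\alpha^\vee$ with $0\le\langle\alpha,\beta'\rangle\le-\langle\alpha,\beta\rangle$. In particular $j>0$ and $|\beta'|\le|\beta|$. There are finitely many cocharacters of bounded norm, so by induction we may assume that $R(\beta')$ is Tate.

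The map from $R(\beta')$ to the stratum of type $\beta'$ is an isomorphism or a $\P^1$-bundle, so that stratum is Tate. Over it, $R(\beta)$ is a fiber bundle with connected structure group. The fiber is the space of sections of given degree of a $\P^1$-bundle on $X$, which is some $R_{p,q}$. So $R(\beta)$ is Tate by Lemma \ref{lem:tate}.

For the last claim take $B\subset P_{-\beta}$. Then $R(\beta)$ is a flag bundle over the scheme in question.
\end{proof}

\subsection{Modifications along a fiber}
Let $C\cong\P^1$ be the coarse space of $\sC$, let $z_1,z_2,z_3$ be the images of the stacky points, and let $C^\circ$ be their complement. For $k\ge3$ and $\mathbf x\in\Lambda_\Q^k$, let $\cN(\mathbf x)$ be the stack parametrizing distinct points $z_4,\dots,z_k\in C^\circ$ together with a family over $X$ of bundles on $C$ with levels $\mathbf x$ at $z_1,\dots,z_k$. By section \ref{sec:parahoric}, $\Bun_G(X\times\sC)$ is a finite disjoint union of such stacks with $k=3$.

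An object of $\cN(\mathbf x)$ has a {\sl generic type} $\lambda$, its type on $X\times\{z\}$ for general $z$. An unmarked point where the type differs from $\lambda$ is a {\sl jump}. By (X2), $|\lambda|$ is upper semicontinuous and $\lambda$ is locally constant on its level sets.

Fix an object and a point $z\in C$. Let $x$ be the level at $z$, which is $0$ if $z$ is unmarked. The residual torsor is an $L_x$-bundle on $X$; let $\beta$ be its type. If $\beta\ne0$, let $x'$ be the first point after $x$ at which the ray $x+\mathbf R_{\geq0}\beta$ crosses an affine root hyperplane. Then
$$K_x\supset K_{x+\varepsilon\beta}=K_{x'-\varepsilon\beta}\subset K_{x'}.$$
The canonical reduction gives an object of level $x+\varepsilon\beta$, which induces an object of level $x'$. We call it the {\sl modification} at $z$. It agrees with the original object away from $z$. If $\beta=0$, the modification changes nothing.

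The new residual bundle has a $P_{-\beta}$-reduction with Levi part $E_\beta$. By Lemma \ref{lem:opposite}, its type $\beta'$ satisfies $|\beta'|\le|\beta|$. If equality holds we choose the representative $\beta'=\beta$. All other representatives of Weyl group orbits are chosen by a rule fixed once and for all.

Iterating gives a sequence $(x_j,\beta_j)_{j\ge0}$, the {\sl history} at $z$. Put
$$\nu(z)=(|\beta_0|^2,|\beta_1|^2,\dots).$$
This is a nonincreasing sequence of natural numbers. Nonincreasing sequences in a well-ordered set are well ordered lexicographically, and we use this order.

\begin{lemma}\label{lem:langton}
We have $|\beta_j|\ge|\lambda|$ for all $j$, with equality for large $j$.
\end{lemma}

\begin{proof}
Choose a Borel subgroup of $L_{x_j}$ containing $T$ for which $\beta_j$ is dominant, and a reduction of the residual bundle to it of degree $\beta_j$. Such reductions form a flag variety. We now have a level structure for an Iwahori subgroup, which is conjugate under the affine Weyl group to the standard one. This amounts to an ordinary $G$-bundle near $X\times\{z\}$, with a Borel reduction on that fiber whose degree is Weyl conjugate to $\beta_j$. We call it a {\sl flagged model}. By (X2) and Lemma \ref{lem:opposite}, its type $\lambda'$ on the fiber satisfies
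\begin{equation}\label{eq:sandwich}
|\lambda|\le|\lambda'|\le|\beta_j|.
\end{equation}

For the second claim, discard finitely many steps so that all $\beta_j$ equal $\beta$. We may assume $\beta\neq0$. The points $x_j$ then run to infinity along a ray in the direction $\beta$. Put $K^j=K_{x_j+\varepsilon\beta}$, and let $\cE_j$ be the $K^j$-torsor on $X$ arising at step $j$.

We claim that $\cE_0$ has compatible reductions to the groups $K^0\cap\dots\cap K^j$, inducing $\cE_j$. Suppose this is known for $j$. The group $K^0\cap\dots\cap K^j$ surjects onto $P_{-\beta}\subset L_{x_{j+1}}$. Indeed, an affine root which vanishes at $x_{j+1}$ and does not increase along the ray is nonnegative at all earlier points. By Lemma \ref{lem:opposite}, $\cE_j$ and $\cE_{j+1}$ define opposite reductions of the residual $L_{x_{j+1}}$-bundle, and hence a reduction to $P_{-\beta}\cap P_\beta$. The preimage of this group in $K^0\cap\dots\cap K^j$ is $K^0\cap\dots\cap K^{j+1}$. This proves the claim.

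An affine root which decreases along the ray eventually becomes negative. So in a given congruence quotient of $K^0$, the image of $K^0\cap\dots\cap K^j$ for large $j$ is an extension of $L_{x_0+\varepsilon\beta}$ by a unipotent group with nonnegative $\beta$-weights. Since $H^1(X,\O(m))=0$ for $m\ge0$, a torsor under this group with Levi part $E_\beta$ is split. Thus $\cE_0$ is split modulo every congruence subgroup.

A flagged model is therefore isomorphic to the constant family $E_\beta$ on every infinitesimal neighborhood of $X\times\{z\}$. The point $E_\beta$ is locally closed in $\Bun_G(X)$, so the generic type is $\beta$.
\end{proof}

\begin{lemma}\label{lem:equisingular}
Consider a family of objects of generic type $\lambda$ over a reduced noetherian base $S$. Let $z\colon S\to C$ be one of the marked points, or a section disjoint from them.
\begin{enumerate}
\item The function $\nu(z)$ on $S$ is upper semicontinuous and takes finitely many values. The history is locally constant on its level sets.
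\item If $\nu(z)$ is constant, then the graph of $z$ does not meet the closure of the set of jumps lying off that graph.
\end{enumerate}
\end{lemma}

\begin{proof}
By (X2), $|\beta_0|$ is upper semicontinuous. On its level sets $\beta_0$ is locally constant and the modification can be made in the family. Repeating this, we see that each finite truncation of $\nu$ is upper semicontinuous, and so $\nu$ is too. An infinite set of values would contain an increasing sequence, giving an infinite descending chain of closed subsets. The history is determined by its terms up to the first with $|\beta_j|=|\lambda|$. This proves (1).

For (2), modify along $z$ until $|\beta_j|=|\lambda|$, and pass to the flag bundle over $S$ parametrizing flagged models. By \eqref{eq:sandwich}, the resulting family has type $\lambda$ along the graph of $z$, hence on a neighborhood of it. Off the graph it agrees with the original family.
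\end{proof}

\subsection{The strata}
Fix $\lambda$ and a tuple $\mathbf h=(h_1,\dots,h_k)$ of histories starting at the levels $\mathbf x$. We also allow tails of histories, for which the initial representative of the type is the one prescribed by $h_i$. Let $\cS(\mathbf h)\subset\cN(\mathbf x)$ consist of the objects of generic type $\lambda$ which have history $h_i$ at $z_i$ and no jumps. It is locally closed by Lemma \ref{lem:equisingular}: once $\lambda$ and the histories are fixed, having no jumps is an open condition.

\begin{proposition}\label{prop:strata}
The stack $\cS(\mathbf h)$ is Tate.
\end{proposition}

\begin{proof}
We use induction on the total number of terms in the histories with $|\beta|>|\lambda|$. It is finite by Lemma \ref{lem:langton}.

Suppose that some $h_i$ begins with $(x,\beta),(x',\beta')$, where $|\beta|>|\lambda|$. Delete its first term to get $\mathbf h'$. Modification at $z_i$ defines a map $\cS(\mathbf h)\to\cS(\mathbf h')$. To undo the modification is to choose a $P_{-\beta}$-reduction, with Levi part $E_\beta$, of the residual $L_{x'}$-bundle. Every such choice is allowed, since by (X1) it induces an object of level $x$ whose residual bundle is $E_\beta$ with its canonical reduction. So the map is a fiber bundle with the connected structure group $\Aut(E_{\beta'})$. Its fiber is Tate by Lemma \ref{lem:reductions}, and Lemma \ref{lem:tate}(5) applies.

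It remains to treat the case where all terms have norm $|\lambda|$. By Lemma \ref{lem:tate}(4), we may replace $\cS(\mathbf h)$ by the flag bundle parametrizing flagged models at all the $z_i$. By \eqref{eq:sandwich}, this is the stack of the following data:
\begin{itemize}
\item distinct points $z_4,\dots,z_k\in C^\circ$;
\item a $G$-bundle on $X\times C$ of type $\lambda$ on {\sl every} fiber;
\item a Borel reduction of prescribed degree on each $X\times\{z_i\}$.
\end{itemize}
The points vary in the complement of a hyperplane arrangement, which is Tate. By (X2), the bundle is the same as a torsor on $C$ under $H=\Aut(E_\lambda)$. The Borel reductions form a fiber bundle with structure group $H^k$ and Tate fiber. So we need only show that $\Bun_H(C)$ is Tate.

Let $L$ be the reductive quotient of $H$. By (X1) and (X2) for $C\cong\P^1$, the stack $\Bun_L(C)$ is stratified by classifying stacks of connected groups, so it is Tate. Filter the unipotent radical of $H$ by its central series. Since coherent $H^2$ vanishes on a curve, this expresses $\Bun_H(C)\to\Bun_L(C)$ as a tower of torsors under vector bundle stacks.
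\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
We work on $\cN(\mathbf x)$ with $k=3$. By Lemmas \ref{lem:tate}(2) and \ref{lem:equisingular}(1), it suffices to treat a locus $\cS$ on which $\lambda$ and the histories at $z_1,z_2,z_3$ are fixed. By Lemma \ref{lem:equisingular}(2), the locus of jumps $J\subset\cS\times C^\circ$ is closed in $\cS\times C$. Hence it is finite over $\cS$.

For a point of $\cS$, list the values of $\nu$ at its jumps in nonincreasing order, and call the list $\sigma$. Such lists are well ordered lexicographically, a proper initial segment being smaller. The function $\sigma$ is locally constructible. We claim that it is upper semicontinuous, and that jumps neither collide nor appear under a specialization preserving $\sigma$.

To check this, take a family over a discrete valuation ring. After a finite extension, the jumps of the generic fiber extend to sections. By Lemma \ref{lem:equisingular}, $\nu$ can only increase along each section. If it stays constant along a section, then no other section has the same limit. Cancel the entries given by these constant sections from the generic and special lists. Each remaining generic entry is strictly smaller than some remaining special entry. So the special list is strictly larger, unless nothing remains of either list. This proves the claim.

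By Lemma \ref{lem:tate}(2) we may now pass to a level set $\cS_\sigma$, with $r$ jumps, say. By the claim, the locus of distinct tuples is closed in the $r$-fold fiber product of $J$ over $\cS_\sigma$. It is thus finite over $\cS_\sigma$, and $\fS_r$ acts transitively on its geometric fibers. The history at each of the $r$ points is locally constant on it. So this locus is a disjoint union of stacks $\cS(\mathbf h)$ with $k=3+r$. We conclude by Proposition \ref{prop:strata} and Lemma \ref{lem:tate}(4).
\end{proof}

\section{The Chow ring of $\cH_{6,g}$}\label{sec:chow}

\subsection{Covers with one prescribed fiber}
We identify $\cB$ with its image in $\cY$. A point $f\colon\P^1\to\cY$ of $\cM$ then determines a sextic cover of the open set $f^{-1}(\cB)$. For a partition $\mu$ of six, let $\cM^\mu\subset\cM$ be the locally closed locus where $f(0)\in\cB$ and this cover is smooth over $0$ with ramification profile $\mu$. No condition is imposed at other points.

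\begin{proposition}\label{prop:profile}
The stack $\cM^\mu$ is Tate.
\end{proposition}

\begin{proof}
For $x\in\Lambda_\Q$, let $\cM_x$ be the stack of families over $\sC$ of bundles on $\P^1$ of level $x$ at $0$. By section \ref{sec:parahoric}, it is open and closed in $\Bun_G(\P(1,N)\times\sC)$ for a suitable $N$. So it is Tate by Theorem \ref{thm:surface}.

Its residual torsor is an $L_x$-bundle on $\sC$. Let $\beta$ be the type of the pullback to $\LL$, and let $\cM_x^{ss}$ be the open locus where $\beta$ is central in $L_x$. We show that $\cM_x^{ss}$ is Tate, by induction on $\dim L_x$. Stratify its complement by $\beta$. The canonical reduction is $\Gamma$-equivariant, so it identifies the stratum of a noncentral type $\beta$ with the open and closed part of $\cM^{ss}_{x+\varepsilon\beta}$ of type $\beta$. This is Tate by induction. Lemma \ref{lem:tate}(2) and (1) complete the inductive step.

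Now let $\cR$ be the stack of maps $\P(1,60)\to\cY$ sending the stacky point to $B\fS_6$. It is open and closed in a finite disjoint union of stacks $\cM_x^{ss}$. Indeed, the condition is that $\beta=0$ and that the resulting homomorphism $\Gamma\to G$ is conjugate to the given one, and homomorphisms from a finite group are rigid. So $\cR$ is Tate. The same holds for the open and closed substack $\cR^\mu$ where a generator of the stabilizer of the stacky point acts with cycle type $\mu$.

It remains to identify $\cR^\mu$ with $\cM^\mu$ as reduced stacks. Let $t$ be a coordinate at $0\in\P^1$. Over a reduced base, a family of covers which is smooth over $0$ with constant profile $\mu$ is \'etale locally $\coprod_i\{y^{\mu_i}=t\}$. Every $\mu_i$ divides $60$. So passing to coarse spaces is an equivalence from \'etale covers of a neighborhood of the stacky point of $\P(1,60)$, of cycle type $\mu$, to such families near $0$. Apply this equivalence near $0$, and leave the map to $\cY$ unchanged away from $0$.
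\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call a pair $(f,t)\in\cM\times\P^1$ {\sl good} if $f(t)\in\cB$ and the associated cover is smooth over $t$. When treating $\cH^s_{d,g}$, require also that $f(t)\in\cB^s$. This is an open condition. Let $\widetilde D$ be the closed complement, $\widetilde D_0\subset\cM$ its fiber over $t=0$, and $D$ its image in $\cM$.

The stack $\cM$ is Tate by Theorem \ref{thm:surface}. The complement of $\widetilde D_0$ is stratified by finitely many of the $\cM^\mu$. So $\widetilde D_0$ is Tate by Proposition \ref{prop:profile}. Let $B\subset PGL_2$ be the stabilizer of $0$. By Lemma \ref{lem:tate}(5), the stacks
$$[\cM/PGL_2]\qquad\text{and}\qquad[\widetilde D/PGL_2]=[\widetilde D_0/B]$$
are Tate.

By Theorem \ref{thm:structure}, $[(\cM\setminus D)/PGL_2]$ is the stack of all (respectively, all simply branched) sextic covers of a smooth rational curve by a smooth, possibly disconnected, curve. It has $\cH_{6,g}$ (respectively $\cH^s_{6,g}$) as a connected component. Proposition \ref{prop:cycle} proves the theorem for $d=6$.

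For $d<6$, adding $6-d$ trivial sheets exhibits $Y\times B\fS_{6-d}$ as another connected component. It has the same Chow ring and cohomology as $Y$.
\end{proof}

\subsection{Vanishing}
Put $n=2g+10$. Let $Z_n$ be the space of connected sextic covers of a fixed $\P^1$, simply branched at $n$ points of $\A^1$ and unbranched over $\infty$, with the sheets over $\infty$ numbered. We need the following case of \cite[Theorem 1.4.2]{LL}.

\begin{theorem}[Landesman--Levy]\label{thm:LL}
There are constants $I$ and $J$ such that, for $n>Ik+J$, the branch map from $Z_n$ to the configuration space of $n$ unordered points of $\A^1$ induces an isomorphism on $H_k(-,\Q)$.
\end{theorem}

The configuration space has no rational homology above degree one. So $H^k(Z_n)=0$ whenever $k\ge2$ and $n>Ik+J$.

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
By Theorem \ref{thm:main}, it suffices to show that $H^{2i}(\cH^s_{6,g})=0$ in the two ranges. The coarse space of $\cH^s_{6,g}$ is finite over $M_{0,n}/\fS_n$, so it is affine of dimension $2g+7$. This gives the vanishing for $i\ge g+4$.

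For the other range we show that $H^*(\cH^s_{6,g})\to H^*(Z_n)$ is injective. Let $\cP\to\cH^s_{6,g}$ be the universal target. Let $\mathrm{Br}\subset\cP$ be the branch divisor, which is finite \'etale over the base. Its normal bundle is pulled back from $[M_{0,n}/\fS_{n-1}]$, so its rational first Chern class is zero.

Suppose that a class $a$ on the base vanishes on $\cP\setminus\mathrm{Br}$. Then its pullback to $\cP$ is pushed forward from $\mathrm{Br}$. By the self-intersection formula its pullback to $\mathrm{Br}$ is zero, so $a=0$.

Next, $[Z_n/\fS_6]\to\cP\setminus\mathrm{Br}$ is a torsor under $\Aut(\A^1)$, and so is a circle bundle up to homotopy. Its Euler class is the first Chern class of a line bundle pulled back from $[M_{0,n+1}/\fS_n]$, so it vanishes. Pullback along this map is therefore injective, as is pullback to the finite cover $Z_n$.

Thus $A^i(\cH^s_{6,g})=0$ for $i\ge1$ and $2g+10>2Ii+J$. For $\epsilon$ small enough, this inequality holds whenever $1\le i\le\epsilon g$.
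\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gonality}]
A pencil of degree $d$ on a curve of gonality exactly $d$ has no base points. So the locus of such curves is the image of an open subset of $\cH_{d,g}$ under a proper surjection. Apply Theorem \ref{thm:main} for $d=2,\dots,6$, together with excision.
\end{proof}

\section{Further directions}

\subsection{The remaining codimensions}
By Theorem \ref{thm:main}, Question \ref{question} in degree six is equivalent to the vanishing of $W_{2i}H^{2i}(\cH^s_{6,g})$ for $0<i\le g+3$. One could try to prove this by expressing the classes of the strata of section \ref{sec:surface} in terms of tautological classes, as is done for the Maroni strata in \cite{PV}. We do not know how to do so.

\subsection{Higher degree}
Sections \ref{sec:tate} and \ref{sec:surface} use nothing about $\sC$ except that its coarse space is rational. The restriction to degree six comes from the need for a rigid bundle with automorphism group $\fS_d$. We know of no such bundle for $d\ge7$, and our argument gives no reason to expect Theorem \ref{thm:main} to hold there.

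\end{document}
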